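\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathscr D}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\var}{\mathrm{var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Alfv\'en waves without weights]{On the ideal magnetohydrodynamics without spatial weights: almost sure stability and generic instability of Alfv\'en waves}
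\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ideal incompressible magnetohydrodynamics (MHD) near a constant magnetic field in $\R^3$, in $\R^2$ and in thin layers. The known global results require the perturbation to be absolutely integrable along the field. We prove the following.

(i). Solutions are global and scatter if the L\'evy areas of the primitives of the data along the field are small.

(ii). Cut arbitrary $H^N$ data of size $\eps$ into unit slabs and give the pieces independent random signs. Then the solution is global and scatters with probability at least $1-Ce^{-c/\eps^2}$. No weight is imposed, and the constants do not depend on the thickness of the layer. For data of any size, the same conclusion holds almost surely once the field is strong enough.

(iii). The randomness cannot be removed. The data in $H^N(\R^3)$ whose solution is global and bounded in $H^1$ form a meagre set.

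The proof of (i) solves the Lagrangian equations in the tensor square of a translation invariant algebra of controlled rough paths.
\end{abstract}

\maketitle

\section{Introduction}

This article asks whether Alfv\'en waves are stable in plain Sobolev spaces, where no rate of decay is imposed on the perturbation. The ideal incompressible MHD system for the velocity $\mathbf v$, the magnetic field $\mathbf b$ and the total pressure $p$ is
\[
\p_t\mathbf v+\mathbf v\cdot\nabla\mathbf v=-\nabla p+\mathbf b\cdot\nabla\mathbf b,\qquad
\p_t\mathbf b+\mathbf v\cdot\nabla\mathbf b=\mathbf b\cdot\nabla\mathbf v,\qquad
\dv\mathbf v=\dv\mathbf b=0 .
\]
Take the background field $e_1=(1,0,0)$, and put $Z_\pm=\mathbf v\pm\mathbf b$ and $z_\pm=Z_\pm\mp e_1$. Then $z=(z_+,z_-)$ satisfies
\begin{equation}\label{MHD}
\p_tz_\pm\mp\p_1z_\pm+z_\mp\cdot\nabla z_\pm=-\nabla p,\qquad \dv z_\pm=0,\qquad z_\pm|_{t=0}=z^0_\pm .
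\end{equation}
The solutions $z_\pm^0(x\pm te_1)$ of the linearized system are the waves discovered by Alfv\'en \cite{Al}.

We write $x=(s,y)$ with $s=x_1$, $y=(x_2,x_3)$, and also $x_h=(x_1,x_2)$. Two domains $\Omega=\R\times\Sigma$ are treated together.
\begin{itemize}
\item The whole space $\Omega=\R^3$. In this case we set $\delta=1$.
\item The layer $\Omega=\R^2\times(\R/2\delta\Z)$, $0<\delta\le1$, with the vertical measure $dx_3/2\delta$. Here the first two components of all vector fields are even in $x_3$ and the third is odd.
\end{itemize}
Fields on the layer satisfy the slip condition on $x_3=\pm\delta$. Those independent of $x_3$ are the planar flows, so $\R^2$ is covered as well.

\subsection{A short review of earlier work}
Bardos, Sulem and Sulem \cite{BSS} obtained global solutions of \eqref{MHD} for small data in weighted H\"older spaces. He, Xu and Yu \cite{HXY} and Cai and Lei \cite{CL} developed the theory in weighted Sobolev spaces. Wei and Zhang \cite{WZ1,WZ2} allowed unequal dissipation coefficients and asked for decay only along the field. Xu \cite{Xu}, whose paper is our starting point, proved estimates in thin domains that are uniform in the thickness, using the weights $\langle x_1\pm t\rangle^{1+\sigma}$. Scattering fields are studied in \cite{LY}.

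In all these works the perturbation is absolutely integrable in $x_1$. Such hypotheses have been removed in the presence of dissipation \cite{DPZ,JRZ}. For the ideal system we know of no global stability result for unweighted Sobolev data, deterministic or random.

Physics suggests that absolute integrability is not the right condition. Iroshnikov \cite{Ir} and Kraichnan \cite{Kr} argued that the distortions caused by successive collisions add up like a random walk. A packet should then survive about $\kappa^{-2}$ collisions with packets of amplitude $\kappa$. This is the time scale of weak Alfv\'en turbulence \cite{GNNP}. The theorems above cover only about $\kappa^{-1}$ collisions.

Our goals are to prove global stability under the square summability condition predicted by this argument, and to show that for deterministic data this condition is insufficient.

\subsection{Difficulties, key observations and strategy}
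A packet of $z_+$ crosses the whole of $z_-$. To first order it is deformed by $\int\nabla z_-\,dx_1$. If $a_j$ is the size of $z_-$ in the $j$th unit slab, weights control this integral through $\sum a_j$, whereas a Sobolev norm controls only $(\sum a_j^2)^{1/2}$. Random signs repair the first order term, but three difficulties remain.

First, each wave is changed by the other and the pressure is nonlocal. The signs therefore lose their independence at once, and there is no evident martingale structure. Second, the primitives of the data behave like Brownian paths, which lie beyond the reach of Young integration. Third, the system is quasilinear, so expansions in the amplitude lose derivatives.

We use three observations.
\begin{enumerate}
\item In Lagrangian coordinates that straighten the magnetic field, \eqref{MHD} is a polynomial equation without loss of derivatives. It involves only products, Riesz transforms and the bilinear map $(F,G)\mapsto\Box^{-1}(F\Box G)$, where $\Box=\p_t^2-\p_s^2$.
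\item Let $\cA$ be a translation invariant Banach algebra on $\R$ that is closed under $(f,g)\mapsto\int f\,dg$. Then all three operations are bounded on spaces built from the tensor square of $\cA$ in null coordinates. The nonlocality of the pressure is harmless, because it is a superposition of translations.
\item The data generate such an algebra if the L\'evy areas between \emph{all translates} of their primitives are bounded. For random data this follows by chaining. Probability is thus used only at $t=0$.
\end{enumerate}

Several ingredients come from elsewhere. Straightening the field in Lagrangian coordinates is taken from \cite{LXZ,AZ}. The div--curl form of the Lagrangian equations goes back to Cauchy; see \cite{ZF}, and \cite{Gi} for the local theory of MHD. Product spaces in null coordinates were used for wave maps in \cite{KT}, and wave maps with Brownian data were solved locally in time in \cite{BLS}. Rough and controlled paths are due to Lyons \cite{Ly} and Gubinelli \cite{Gu}. Random data for wave equations are studied in \cite{BT}, and randomization in physical space appears in \cite{Mu}. A contrast between measure and category, for rough data, appears in \cite{ST}.

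\subsection{Statement of the results}
Fix $r\in(2,3)$ and an integer $k\ge3$, and put $N=k+14$. Let
\[
\cD=(\p_1,\p_2,\delta\p_3),\qquad
\sD_j=\{\cD^\gamma,\ \cD^\gamma\p_\alpha:\ |\gamma|\le j-1,\ \alpha=1,2,3\},\qquad
\|z\|_{H^j_\delta}^2=\sum_{D\in\sD_j}\|Dz\|_{L^2(\Omega)}^2 .
\]
On $\R^3$ this is the usual $H^j$ norm. On the layer it has the anisotropic scaling of \cite{Xu}, without the weights. Let $\PP$ be the Leray projection and $\QQ=I-\PP$.

We use the standard local theory \cite{Sc,CKS}. Divergence free data in $H^j$, $j\ge3$, have a unique maximal solution, continuous in $H^j$, which continues as long as $\int\|\nabla z\|_{L^\infty}dt$ is finite. We say that $z$ \emph{scatters} if there are $z_\pm^\infty\in H^k$ with
\[
\|z_\pm(t)-z_\pm^\infty(\cdot\pm te_1)\|_{H^{k-1}}\to0\qquad(t\to+\infty).
\]

\subsubsection{A criterion for global existence}
For a function $R(a,b)$ defined for $a<b$, its $q$-variation is
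\[
[R]_q=\sup_{a_0<\dots<a_n}\Bigl(\sum_i|R(a_i,a_{i+1})|^q\Bigr)^{1/q}.
\]
For continuous $\phi,\psi$ on $\R$ let
\[
\cM(\phi,\psi)=\sup_{h\in\R}\Bigl[\iint_{a<\sigma<\sigma'<b}\phi(\sigma)\psi(\sigma'+h)\,d\sigma d\sigma'\Bigr]_{r/2}.
\]
A pair of vector fields $f=(f_+,f_-)\in H^N_\delta$ is called \emph{$\rho$-admissible} if there is $m\ge0$ on $\Sigma$ with $\|m\|_{L^3}+\sup m\le\rho$ such that
\begin{equation}\label{adm}
\|F(\cdot,y)\|_{L^2\cap L^\infty}\le m(y),\qquad
\cM\bigl(F(\cdot,y),\tilde F(\cdot,y')\bigr)\le m(y)m(y')
\end{equation}
for all $y,y'\in\Sigma$ and all components $F$ of $Df$ and $\tilde F$ of $\tilde Df$, with $D,\tilde D\in\sD_{k+10}$.

\begin{theorem}\label{T1}
There are $\rho_0,C>0$, depending only on $k$ and $r$, with the following property. If $f$ is $\rho$-admissible and $\rho\le\rho_0$, then the solution of \eqref{MHD} with $z_\pm^0=\PP f_\pm$ is global, scatters, and satisfies
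\[
\sup_{t\in\R}\|z(t)\|_{H^k_\delta}\le C\bigl(\|f\|_{H^k_\delta}+\rho^2\bigr).
\]
\end{theorem}

Since $\cM(\phi,\psi)\le\|\phi\|_{L^1}\|\psi\|_{L^1}$, small weighted data of this regularity are admissible. The point of \eqref{adm} is that it also detects cancellation.

\subsubsection{Almost sure stability}
Our main result is the following. For $j\in\Z$, let $f_j=(f_{+,j},f_{-,j})$ be real vector fields supported in $\{|x_1-j|\le1\}$. Let $g_j$ be independent signs with $\Prob(g_j=\pm1)=\frac12$. Set
\[
\eps^2=\sum_j\|f_j\|_{H^N_\delta}^2<\infty,\qquad f^\omega=\sum_jg_jf_j,\qquad z_\pm^0=\PP f^\omega_\pm .
\]

\begin{theorem}\label{T2}
There are $c,C>0$, depending only on $k$ and $r$, such that the following hold.

{\rm(i)} Let $0<\rho\le\rho_0$. Outside an event of probability at most $C\exp(-c\rho^2/\eps^2)$, the solution of \eqref{MHD} is global, scatters, and satisfies
\[
\sup_{t\in\R}\|z(t)\|_{H^k_\delta}\le C(\eps+\rho^2).
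\]

{\rm(ii)} Let $\eps$ be arbitrary. Almost surely there is $B_*<\infty$ such that, for every background field $Be_1$ with $B\ge B_*$, the solution with perturbation $z^0$ is global, is bounded in $H^k_\delta$, and scatters to linear waves of speed $B$.
\end{theorem}

\begin{remark}
1. For any divergence free $z^*\in H^N_\delta$ we may take $f_j=\chi(x_1-j)z^*$, with a smooth partition of unity. Then $\eps\sim\|z^*\|_{H^N_\delta}$, and the signs $g_j\equiv1$ return $z^*$. Randomization does not improve decay: if the $f_j$ are divergence free with disjoint supports, then $|z^0_\pm|$ does not depend on the signs.

2. For a train of $L$ packets of amplitude $\kappa$ we have $\eps^2\sim\kappa^2L$. Weighted theorems need $\kappa L\ll1$. Theorem \ref{T2} needs only $\kappa^2L\ll1$, which is the Iroshnikov--Kraichnan count with no loss. We do not derive a kinetic equation.

3. The norm bounded uniformly in time has $14$ derivatives fewer than that of the data. We have not optimized this number. On the layer our data extend smoothly by reflection, which is not required in \cite{Xu}.
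\end{remark}

\subsubsection{Generic instability}

\begin{theorem}\label{T3}
Let $j\ge3$. In the space of divergence free pairs in $H^j(\R^3)$, the data whose solution exists for all $t\ge0$ and is bounded in $H^1$ form a meagre set.
\end{theorem}

Thus the constant field is unstable in $H^N(\R^3)$ in the sense of category, although it is stable in the sense of measure.

\medskip
\noindent{\bf Notations.} We write $\tau_hF=F(\cdot+h)$. For a function $w$ on $\R$, we put $w_{ab}=w(b)-w(a)$, denote by $[w]_q$ the $q$-variation of these increments, and set $\|w\|_\var=\sup|w|+[w]_r$. A function with $\|w\|_\var<\infty$ has limits at $\pm\infty$. Repeated Greek indices are summed over $1,2,3$. In Sections 2--4, implicit constants depend only on $k$ and $r$.

\section{An algebra of paths, the characteristic variables and the estimate for the pressure}

\subsection{An algebra closed under integration}
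For $C^1$ functions $f,g$ on $\R$ let $A_{f,g}(a,b)=\int_a^b(f-f(a))g'\,d\sigma$. For $a<\theta<b$,
\begin{equation}\label{chen}
A_{f,g}(a,b)+A_{g,f}(a,b)=f_{ab}g_{ab},\qquad
A_{f,g}(a,b)=A_{f,g}(a,\theta)+A_{f,g}(\theta,b)+f_{a\theta}g_{\theta b}.
\end{equation}
The next lemma is a form of Gubinelli's estimate \cite{Gu}.

\begin{lemma}\label{sew}
Let $f,g,w\in C^1(\R)$ and $f_{ab}=\phi(a)w_{ab}+R(a,b)$. If the four quantities on the right are finite, then
\[
[A_{f,g}]_{r/2}\lesssim\|\phi\|_\var[A_{w,g}]_{r/2}+[R]_{r/2}[g]_r .
\]
\end{lemma}

\begin{proof}
Let $\Xi(a,b)=f(a)g_{ab}+\phi(a)A_{w,g}(a,b)$. By \eqref{chen},
\[
\Xi(a,\theta)+\Xi(\theta,b)-\Xi(a,b)=R(a,\theta)g_{\theta b}+\phi_{a\theta}A_{w,g}(\theta,b).
\]
Put $M=[R]_{r/2}[g]_r+[\phi]_r[A_{w,g}]_{r/2}$. Consider the $r/2$-th powers of the variations of $R$ and $A_{w,g}$ on $[a,b]$, and the $r$-th powers of those of $g$ and $\phi$. Divide each by its value on $\R$, omitting those that vanish, and let $\omega(a,b)$ be the sum. Then $\omega$ is superadditive, $\omega\le4$, and the last display is at most $M\omega(a,b)^{3/r}$ in modulus.

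A partition $(a_i)$ of $[a,b]$ into $n\ge2$ intervals has an interior point with $\omega(a_{i-1},a_{i+1})\le2\omega(a,b)/(n-1)$. Removing such points one at a time, and using $3/r>1$, we get
\[
\Bigl|\sum_i\Xi(a_i,a_{i+1})-\Xi(a,b)\Bigr|\lesssim M\omega(a,b)^{3/r}.
\]
As the mesh tends to zero the sum tends to $\int_a^bfg'$, because $A_{w,g}(a,b)=O((b-a)^2)$ locally. Hence $|A_{f,g}(a,b)-\phi(a)A_{w,g}(a,b)|\lesssim M\omega(a,b)^{3/r}$. Taking the $r/2$-variation proves the lemma.
\end{proof}

Let $\cW\ni0$ be a translation invariant set of $C^1$ functions with $w(-\infty)=0$ and
\begin{equation}\label{W}
\|w'\|_{L^2\cap L^\infty}\le1,\qquad [A_{w,\tilde w}]_{r/2}\le1\qquad(w,\tilde w\in\cW).
\end{equation}
No constant below depends on $\cW$. By \eqref{chen}, $[w]_r\le\sqrt2$ on $\cW$. For $w\in\cW$ and complex $g\in C^1(\R)$ define
\[
\|g\|_w=\sup|g|+\|g'\|_{L^2\cap L^\infty}+\inf\bigl\{\|\psi\|_\var+[S]_{r/2}:\ g_{ab}=\psi(a)w_{ab}+S(a,b)\bigr\}.
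\]
Let $\cA$ be the space of functions with finite norm
\[
\|g\|_\cA=\inf\Bigl\{\sum_n\|g_n\|_{w_n}:\ g=\sum_ng_n,\ w_n\in\cW\Bigr\}.
\]
This norm controls $\|g\|_\var$ and $\|g'\|_{L^2\cap L^\infty}$. Absolutely convergent series converge, so $\cA$ is a Banach space. Translations are isometries of $\cA$. Moreover $\|1\|_\cA\le1$, and $\|w\|_\cA\lesssim1$ for $w\in\cW$.

\begin{lemma}\label{alg}
For $f,g\in\cA$ the improper integral $(f\succ g)(s)=\int_{-\infty}^sfg'\,d\sigma$ exists, and
\[
\|f\succ g\|_\cA+\|fg\|_\cA\lesssim\|f\|_\cA\|g\|_\cA .
\]
If $f$ is real, then $\|e^{if}\|_\cA\lesssim(1+\|f\|_\cA)^3$.
\end{lemma}

\begin{proof}
Let $\|f\|_w\le1$ and $\|g\|_{\tilde w}\le1$. Lemma \ref{sew} and \eqref{W} give $[A_{g,w}]_{r/2}\lesssim1$. Then $[A_{w,g}]_{r/2}\lesssim1$ by \eqref{chen}, and Lemma \ref{sew} gives $[A_{f,g}]_{r/2}\lesssim1$. By bilinearity,
\begin{equation}\label{area}
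[A_{f,g}]_{r/2}\lesssim\|f\|_\cA\|g\|_\cA\qquad(f,g\in\cA).
\end{equation}

Now let $F\in C^1$ satisfy $\|F\|_\var\le M$ and $[A_{F,g}]_{r/2}\le M\|g\|_\cA$ for all $g\in\cA$. If $g_{ab}=\psi(a)w_{ab}+S(a,b)$, then
\[
\int_a^bFg'=(F\psi)(a)w_{ab}+F(a)S(a,b)+A_{F,g}(a,b).
\]
So a primitive of $Fg'$ has finite $r$-variation, $F\succ g$ exists, and $\|F\succ g\|_w\lesssim M\|g\|_w$. Summing over a decomposition of $g$, we obtain $\|F\succ g\|_\cA\lesssim M\|g\|_\cA$.

By \eqref{area} this applies to $F=f$. The product is handled by $fg=(fg)(-\infty)+f\succ g+g\succ f$.

For $F=e^{if}$ with $f$ real, $F_{ab}=iF(a)f_{ab}+O(|f_{ab}|^2)$. Lemma \ref{sew} with $w=f$, together with \eqref{area}, allows us to take $M\lesssim(1+\|f\|_\cA)^2$. We conclude from $F=F(-\infty)+iF\succ f$.
\end{proof}

\subsection{The characteristic variables}
Put $u=s+t$ and $\bar u=s-t$, so that $\Box=\p_t^2-\p_s^2=-4\p_u\p_{\bar u}$. Let $\cB$ be the space of functions of $(t,s)$ with finite norm
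\[
\|F\|_\cB=\inf\Bigl\{\sum_n\|f_n\|_\cA\|g_n\|_\cA:\ F=\sum_nf_n(u)g_n(\bar u)\Bigr\}.
\]
It is a Banach space on which translations in $s$ are isometries. The following facts are clear for one product $f(u)g(\bar u)$, and follow in general by summation.

\begin{itemize}
\item[(B1)] $\|FG\|_\cB\lesssim\|F\|_\cB\|G\|_\cB$.
\item[(B2)] $F$, $\p_uF$, $\p_{\bar u}F$ and $\Box F$ are continuous and bounded by $C\|F\|_\cB$. The last three obey the same bound in $L^2_s$ at each time.
\item[(B3)] As $t\to+\infty$, $F(t,s\mp t)$ converges pointwise, and $((\p_t\pm\p_s)F)(t,s\mp t)$ converges in $L^2_s$.
\end{itemize}

\begin{lemma}\label{null}
For $F,G\in\cB$, let $\cI(F,G)$ be the solution of $\Box\cI=F\Box G$ with zero Cauchy data at $t=0$. Then $\|\cI(F,G)\|_\cB\lesssim\|F\|_\cB\|G\|_\cB$.
\end{lemma}

\begin{proof}
It suffices to take $F=f_1(u)f_2(\bar u)$ and $G=g_1(u)g_2(\bar u)$. With $h_i=f_i\succ g_i$ we have
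\[
\cI(F,G)=\bigl(h_1(u)-h_1(\bar u)\bigr)h_2(\bar u)-(h_2\succ h_1)(u)+(h_2\succ h_1)(\bar u).
\]
Indeed, the right side vanishes on $u=\bar u$, and so does its $u$-derivative $h_1'(u)(h_2(\bar u)-h_2(u))$. Its mixed derivative is $h_1'(u)h_2'(\bar u)=F\p_u\p_{\bar u}G$. Now apply Lemma \ref{alg}.
\end{proof}

\subsection{The estimate for the pressure}
Let $\cZ$ be $\cA$ or $\cB$. We regard a function of $x$, or of $(t,x)$, as a map $y\mapsto F(y)\in\cZ$, and write $|F|_q=\bigl\|\,\|F(y)\|_\cZ\bigr\|_{L^q(\Sigma)}$. Let $\mathcal C$ consist of the uniformly continuous maps $\Sigma\to\cZ$ with
\[
\|F\|_{\mathcal C}=|F|_\infty+\sup_{h\in\R^2\times\{0\}}|h|^{-1/2}|\tau_hF-F|_\infty<\infty .
\]
Let $E^j_q=E^j_q(\cZ)$ be the Banach space with norm
\[
\|F\|_{q,j}=\sum_{|\gamma|\le j}\bigl(\|\cD^\gamma F\|_{\mathcal C}+|\cD^\gamma F|_q\bigr).
\]
Note that $E^j_2\subset E^j_3\subset E^j_4\subset E^j_\infty$.

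For $F\in\mathcal C$, the map $\R^3\ni h\mapsto\tau_hF$ is continuous in $|\cdot|_\infty$. Hence convolution with a kernel in $L^1(\R^3)$ is a Bochner integral. If also $\p_\alpha F\in\mathcal C$, then $\tau_{he_\alpha}F-F=\int_0^h\tau_{\sigma e_\alpha}\p_\alpha F\,d\sigma$, so the derivative exists in $|\cdot|_\infty$.

The product, $\succ$ and $\cI$ are bounded bilinear maps that commute with translations. They therefore obey the Leibniz rule, and are bounded from $E_4^j\times E_4^j$ to $E^j_2$ and from $E^j_\infty\times E^j_q$ to $E^j_q$.

\begin{lemma}\label{riesz}
The operators $R_{\alpha\beta}=\p_\alpha\p_\beta\Delta^{-1}$, defined by the series in the proof, satisfy $\|R_{\alpha\beta}F\|_{4,j}\lesssim\|F\|_{3,j}$, uniformly in $\delta$.
\end{lemma}

\begin{proof}
We may take $j=0$. We set $R_{33}=I-R_{11}-R_{22}$, so by symmetry we may assume $\alpha\le2$. Let $\sum_{n\in\Z}\varphi(2^{-n}\xi_h)=1$ be a smooth dyadic partition of the horizontal frequencies. Define
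\[
R_{\alpha\beta}F=\sum_nK_n*F,\qquad K_n=2^{3n}K_0(2^n\cdot),\qquad \widehat K_0=\varphi(\xi_h)\xi_\alpha\xi_\beta/|\xi|^2 .
\]
The Fourier transform of $K_0$ in $x_h$ alone is
\[
\varphi(\xi_h)\frac{\xi_\alpha\xi_\beta}{2|\xi_h|}e^{-|\xi_h||x_3|}\quad(\beta\le2),\qquad
\frac i2\varphi(\xi_h)\xi_\alpha\operatorname{sgn}(x_3)e^{-|\xi_h||x_3|}\quad(\beta=3).
\]
Thus $|K_0|+|\nabla_hK_0|\lesssim\langle x\rangle^{-10}$, and $\int K_0\,dx_h=0$ for each $x_3$. If $\|F\|_{3,0}\le1$, it follows that
\[
|K_n*F|_\infty\lesssim2^{-n/2},\qquad|\nabla_hK_n*F|_\infty\lesssim2^{n/2},\qquad|K_n*F|_3\lesssim1 .
\]
The H\"older seminorm is bounded because $\sum_n\min(2^{-n/2},|h|2^{n/2})\lesssim|h|^{1/2}$. For $n\ge0$, interpolation gives $|K_n*F|_4\lesssim2^{-n/8}$.

For $n<0$, the function $\|K_n*F(y)\|_\cZ$ is at most the convolution on $\Sigma$ of $\|F(\cdot)\|_\cZ$ with a scalar kernel. On $\R^2$ this kernel is $C2^{2n}\langle2^ny\rangle^{-9}$. On the layer we periodize and use $2^n\delta\le1$, which gives $C2^n\langle2^nx_2\rangle^{-8}$ with respect to the normalized measure. In both cases Young's inequality yields $|K_n*F|_4+|K_n*F|_\infty\lesssim2^{n/12}$. So the series converges in $|\cdot|_4$ and $|\cdot|_\infty$, with the stated bound.
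\end{proof}

On functions in $L^2(\Omega)$ the same series converges to the usual Fourier multiplier. Accordingly we write $(\QQ V)^\alpha=R_{\alpha\beta}V^\beta$ and $\PP=I-\QQ$ on $E_3^j$ as well. These operators commute with spatial derivatives, with $\p_t$ and with $\Box$. For $V\in E^1_3$,
\begin{equation}\label{hodge}
\p_\nu(\QQ V)^\alpha=R_{\alpha\nu}\dv V,\qquad
\p_\nu(\PP V)^\alpha=R_{\beta\nu}(\p_\beta V^\alpha-\p_\alpha V^\beta).
\end{equation}
Indeed, the two sides have the same horizontal dyadic blocks. Their difference is bounded, hence independent of $x_h$, and it vanishes because it lies in $L^4$ in $y$.

\section{Proof of Theorem \ref{T1}}

Let $\cX(\cZ)$ be the space of real vector fields, with the prescribed parity on the layer, for which
\[
\|Y\|_\cX=\|Y\|_{4,k-1}+\|\nabla Y\|_{4,k-1}<\infty .
\]
All maps below preserve reality and parity. Put $\hat Y=(Y^1,Y^2,Y^3/\delta)$. On the layer $Y^3=\int_0^{x_3}\p_3Y^3$, so in both cases
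\begin{equation}\label{hat}
\|\hat Y\|_{\infty,k-1}\lesssim\|Y\|_\cX .
\end{equation}

\subsection{The algebra generated by the data}
Let $F$ be a component of $Df$ with $D\in\sD_{k+10}$. By \eqref{adm} and \eqref{chen}, a primitive of $F(\cdot,y)$ has $r$-variation at most $\sqrt2\,m(y)$. Hence $w_{F,y}(s)=\int_{-\infty}^sF(\sigma,y)\,d\sigma$ exists and is bounded by $\sqrt2\,m(y)$.

Consider the real absolutely convex combinations of translates of the functions $w_{F,y}/m(y)$, where $m(y)>0$. Let $\cW$ consist of $0$ and of the functions that vanish at $-\infty$ and whose derivatives are locally uniform limits of derivatives of such combinations. The bounds \eqref{W} hold for the translates by \eqref{adm}. They pass to combinations by bilinearity, and to limits by lower semicontinuity. We use the spaces of Section 2 for this $\cW$.

Let $\widetilde W_\pm=\int_{-\infty}^sf_\pm\,d\sigma$ and $D\in\sD_{k+9}$. By bounded convergence, $D\widetilde W=\int_{-\infty}^sDf\,d\sigma$, so $\|D\widetilde W(y)\|_\cA\lesssim m(y)$. The difference $\tau_hD\widetilde W-D\widetilde W$ is a primitive of $\int_0^1\tau_{\theta h}(h\cdot\nabla Df)\,d\theta$. Approximating this integral by Riemann sums, we see that for each $y$ the components of the difference lie in
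\[
C\rho\,(|h_1|+|h_2|+|h_3|/\delta)\,\cW .
\]
Therefore $\|\widetilde W\|_{3,k+8}+\|\nabla\widetilde W\|_{3,k+8}\lesssim\rho$. By Lemma \ref{riesz}, $W_\pm=\PP\widetilde W_\pm$ satisfies
\begin{equation}\label{data}
\p_sW_\pm=z_\pm^0,\qquad\|W_\pm\|_{4,k+8}+\|\nabla W_\pm\|_{4,k+8}\lesssim\rho .
\end{equation}

\subsection{Straightening the initial magnetic field}

\begin{lemma}\label{comp}
Let $Y,Y'$ lie in a sufficiently small fixed ball of $\cX(\cA)$, and let $X=\mathrm{id}+Y$. For $W\in E_4^{k+8}(\cA)$ the integral
\[
J(W,Y)(s,y)=\int_{-\infty}^s(\p_sW)(X(\sigma,y))\,d\sigma
\]
exists, and
\[
\|J(W,Y)\|_{4,k-1}\lesssim\|W\|_{4,k+8},\qquad
\|J(W,Y)-J(W,Y')\|_{4,k-1}\lesssim\|W\|_{4,k+8}\|Y-Y'\|_\cX .
\]
If also $\nabla W\in E_4^{k+8}$, then
\begin{equation}\label{dJ}
\p_\alpha J(W,Y)=\p_\alpha X^\beta\succ J(\p_\beta W,Y).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{hat} we may assume $|\hat Y|\le1$ pointwise. Take $\chi\in C_c^\infty((-\pi,\pi)^3)$ equal to $1$ on the unit ball. For $\ell\in\Z^3$ put
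\[
W_\ell=(2\pi)^{-3}\int\chi(h)e^{-i\ell\cdot h}\,\tau_{(h_1,h_2,\delta h_3)}W\,dh .
\]
Integration by parts gives $\|\cD^\gamma W_\ell\|_{4,0}\lesssim\langle\ell\rangle^{|\gamma|-k-8}\|W\|_{4,k+8}$ for $|\gamma|\le k-1$. Fourier inversion in $h$ gives $(\p_sW)\circ X=\sum_\ell e^{i\ell\cdot\hat Y}\p_sW_\ell$.

Lemma \ref{alg} shows that $|e^{i\ell\cdot\hat Y}|_\infty\lesssim\langle\ell\rangle^3$. To estimate differences we use
\[
e^{iP}-e^{iP'}=i(P-P')\int_0^1e^{i(\theta P+(1-\theta)P')}d\theta,
\]
which costs one more factor $\langle\ell\rangle$. Applying this to H\"older differences, and then using the chain rule, we find for $|\gamma|\le k-1$
\[
\|\cD^\gamma e^{i\ell\cdot\hat Y}\|_{\mathcal C}\lesssim\langle\ell\rangle^{|\gamma|+4},\qquad
\|\cD^\gamma(e^{i\ell\cdot\hat Y}-e^{i\ell\cdot\hat Y'})\|_{\mathcal C}\lesssim\langle\ell\rangle^{|\gamma|+5}\|Y-Y'\|_\cX .
\]
By the Leibniz rule, the terms of $\sum_\ell e^{i\ell\cdot\hat Y}\succ W_\ell$ and their differences obey the two claimed bounds with a factor $\langle\ell\rangle^{-4}$. So the series converges in $E_4^{k-1}$. Its sum vanishes at $s=-\infty$ and has $s$-derivative $(\p_sW)\circ X$, so it equals $J(W,Y)$.

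Finally, the two sides of \eqref{dJ} have the same $s$-derivative, and both vanish at $s=-\infty$. For the left side this holds because it is a limit in $\cA$ of difference quotients.
\end{proof}

By Lemma \ref{comp} and \eqref{data}, the map $Y\mapsto\frac12J(W_+-W_-,Y)$ is a contraction on a ball of radius $C\rho$ in $\cX(\cA)$ if $\rho_0$ is small. Let $Y_0$ be its fixed point and $X_0=\mathrm{id}+Y_0$. Then $\p_sX_0=\mathbf b_0\circ X_0$, where $\mathbf b_0=e_1+\frac12(z^0_+-z^0_-)$.

Since $\dv\mathbf b_0=0$, the Jacobian of $X_0$ is independent of $s$. By \eqref{dJ}, $\nabla Y_0\to0$ as $s\to-\infty$. Hence $\det\nabla X_0=1$.

Put $P_\pm=J(W_\pm,Y_0)$ and $Y^{\rm lin}=\frac12\bigl(P_+(u,y)-P_-(\bar u,y)\bigr)$. Then
\begin{equation}\label{lin}
\|Y^{\rm lin}\|_{\cX(\cB)}\lesssim\rho,\quad \Box Y^{\rm lin}=0,\quad Y^{\rm lin}|_{t=0}=Y_0,\quad
(\p_t\pm\p_s)Y^{\rm lin}=(z_\pm^0\circ X_0)(s\pm t,y).
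\end{equation}

\subsection{The global Lagrangian solution}
We regard $\nabla Y$ as the Jacobian matrix, and define
\[
q(Y)=\int_0^1\bigl(\operatorname{adj}(I+\theta\nabla Y)-I\bigr)Y\,d\theta .
\]
Jacobi's formula and the Piola identity give
\begin{equation}\label{piola}
\dv q(Y)=\det(I+\nabla Y)-1-\dv Y .
\end{equation}
Both $q(Y)$ and $\dv q(Y)$ are polynomials in $(Y,\nabla Y)$ with only quadratic and cubic terms. Set
\[
N_1(Y)^\alpha=\cI(\p_\alpha Y^\beta,Y^\beta),\qquad N_2(Y)=\cI(1,q(Y)).
\]

\begin{proposition}\label{fix}
If $\rho_0$ is small, there is $Y\in\cX(\cB)$ with $\|Y\|_\cX\lesssim\rho$ and
\begin{equation}\label{FP}
Y=Y^{\rm lin}-\PP N_1(Y)-\QQ N_2(Y).
\end{equation}
Moreover $N_1(Y)$, $\curl N_1(Y)$, $N_2(Y)$ and $\dv N_2(Y)$ are bounded by $C\rho^2$ in $E_2^{k-1}(\cB)$.
\end{proposition}

\begin{proof}
Second derivatives of $Y$ cancel in the curl of $N_1$:
\[
\p_\nu N_1^\alpha-\p_\alpha N_1^\nu=\cI(\p_\alpha Y^\beta,\p_\nu Y^\beta)-\cI(\p_\nu Y^\beta,\p_\alpha Y^\beta).
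\]
Also $\dv N_2=\cI(1,\dv q(Y))$. By \eqref{piola}, the four quantities in the statement are therefore sums of bilinear and trilinear expressions in $(Y,\nabla Y)$, formed with products and $\cI$. On the ball $\|Y\|_\cX\le\lambda\le1$ they are bounded by $C\lambda^2$ in $E_2^{k-1}$, and are Lipschitz with constant $C\lambda$.

By Lemma \ref{riesz} and \eqref{hodge}, the same bounds hold for $\PP N_1+\QQ N_2$ in $\cX(\cB)$. The contraction principle applies with $\lambda=C\rho$.
\end{proof}

\subsection{Return to the Eulerian variables}
Let $X=\mathrm{id}+Y$ and $\zeta_\pm=(\p_t\pm\p_s)Y$. Since $k\ge3$, (B2) shows that $Y$ and $\nabla Y$ are $C^2$ in $(t,x)$. Also $|\nabla Y|\le\frac12$, so $X(t,\cdot)$ is a diffeomorphism of $\Omega$. Define $z_\pm=\zeta_\pm\circ X^{-1}$, so that
\[
Z_\pm\circ X=(\p_t\pm\p_s)X .
\]
The nonlinear terms in \eqref{FP} have zero Cauchy data. Hence $z|_{t=0}=z^0$ by \eqref{lin}.

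\medskip
{\bf Step 1. The equations.} Apply $\Box$ to \eqref{FP}. By (B2) and Proposition \ref{fix}, at each time we obtain the following identity in $L^2(\Omega)$:
\begin{equation}\label{box}
\Box Y=-\PP\bigl((\nabla Y)^T\Box Y\bigr)-\QQ\,\Box q(Y).
\end{equation}
Its divergence and \eqref{piola} give $\Box\det\nabla X=0$. The Cauchy data of $\det\nabla X$ are $(1,0)$, because $\det\nabla X_0=1$ and $\dv z^0_\pm=0$. So $\det\nabla X\equiv1$. Applying $\p_t\pm\p_s$ to this identity gives $\dv z_\pm=0$.

Applying $\PP$ to \eqref{box} gives $\PP((\nabla X)^T\Box Y)=0$. Thus $(\nabla X)^T\Box Y=-\nabla(p\circ X)$ for some $p$ with $\nabla p\in L^\infty_tL^2$. By the chain rule,
\[
(\p_tz_\pm+Z_\mp\cdot\nabla z_\pm)\circ X=(\p_t\mp\p_s)\zeta_\pm=\Box Y=-(\nabla p)\circ X .
\]
This is \eqref{MHD}.

\medskip
{\bf Step 2. The uniform bounds.} By \eqref{lin} and \eqref{FP},
\begin{equation}\label{zeta}
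\zeta_\pm=(z_\pm^0\circ X_0)(s\pm t,y)-\PP(\p_t\pm\p_s)N_1-\QQ(\p_t\pm\p_s)N_2 .
\end{equation}
By (B2), Proposition \ref{fix}, \eqref{hodge} and the $L^2$ boundedness of $R_{\alpha\beta}$, the last two terms are bounded by $C\rho^2$ in $H^k_\delta$ at each time.

Composition with $X(t,\cdot)$ or its inverse is uniformly bounded on $H^k_\delta$. Indeed, in the variables $(x_h,x_3/\delta)$ the map $X$ becomes $\mathrm{id}+\hat Y$, and $\hat Y$ is small in $C^{k-1}$ by \eqref{hat}. This handles the operators $\cD^\gamma$. For $\cD^\gamma\p_\alpha$, apply the chain rule once and use the bounds on $\cD^\gamma\nabla Y$. Therefore
\[
\sup_t\|z(t)\|_{H^k_\delta}\lesssim\|f\|_{H^k_\delta}+\rho^2,\qquad \sup_t\|\nabla z(t)\|_{L^\infty}\lesssim\rho,
\]
where the second bound comes directly from (B2).

The $L^2$ energy inequality for the difference of two solutions now shows that $z$ coincides with the maximal $H^N$ solution. That solution is global because $\nabla z$ is bounded.

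\medskip
{\bf Step 3. Scattering.} By \eqref{zeta}, (B3) and dominated convergence in $y$, the fields $\zeta_\pm(t,\cdot\mp te_1)$ converge in $L^2(\Omega)$ as $t\to+\infty$.

The maps $X_\pm^t(x)=x+Y(t,x\mp te_1)$ preserve volume, are uniformly bi-Lipschitz, and converge pointwise by (B3). So they and their inverses converge locally uniformly. It follows that
\[
z_\pm(t,\cdot\mp te_1)=\zeta_\pm(t,\cdot\mp te_1)\circ(X^t_\pm)^{-1}
\]
converges in $L^2$. By Step 2 the limit lies in $H^k$, and interpolation gives convergence in $H^{k-1}$. This proves Theorem \ref{T1}. \qed

\section{Proof of Theorem \ref{T2}}

We must bound the areas for all intervals and all relative translations at once.

\begin{lemma}\label{chain}
Let $d,\tilde d\in\ell^2(\Z)$. There is a random variable $M$ with $\Prob(M>\Lambda)\le Ce^{-c\Lambda}$ for all $\Lambda>0$, such that
\[
\cM\Bigl(\sum_ig_id_i\,\kappa(\cdot-i),\ \sum_jg_j\tilde d_j\,\tilde\kappa(\cdot-j)\Bigr)\le M\|d\|_{\ell^2}\|\tilde d\|_{\ell^2}
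\]
for all continuous $\kappa,\tilde\kappa$ bounded by $1$ and supported in $[-2,2]$.
\end{lemma}

\begin{proof}
Normalize $\|d\|_{\ell^2}=\|\tilde d\|_{\ell^2}=1$. Let $\mathcal T$ be the countable family of finite sets
\[
T=\{(i,j)\in\Z^2:\ i>t_1,\ j<t_2,\ j-i>t_3\},\qquad t_1,t_2,t_3\in\R .
\]
Let $\mu$ be the probability measure on $\Z^2$ with masses $|d_i|^2|\tilde d_j|^2$, and put
\[
S_T=\sum_{(i,j)\in T,\ i\ne j}g_ig_jd_i\tilde d_j .
\]

{\bf Step 1. Chaining.} We have $\mathbb E|S_T-S_{T'}|^2\le2\mu(T\triangle T')$. Bonami's inequality \cite[Theorem 9.21]{OD} states that $\|S\|_{L^q}\le(q-1)\|S\|_{L^2}$ for real polynomials $S$ of degree two in the signs and $q\ge2$. Consequently
\begin{equation}\label{tail}
\Prob\bigl(|S_T-S_{T'}|>\lambda\,\mu(T\triangle T')^{1/2}\bigr)\le Ce^{-c\lambda}.
\end{equation}

Each $T$ is an intersection of three half planes, taken from three nested families. For $n\ge0$, classify these triples by the integer parts of $3\cdot2^n\mu(H)$ for their three half planes $H$. There are at most $C8^n$ classes. Two sets in the same class have a symmetric difference of measure at most $2^{-n}$.

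Choose one set from each class. Let $T_n$ be the representative of $T$, except that $T_n=\emptyset$ if $\mu(T)\le2^{-n}$. Then $\mu(T\triangle T_n)\le2^{-n}$, and there are at most $C64^n$ pairs $(T_n,T_{n+1})$. By \eqref{tail}, for large $\Lambda$, outside an event of probability at most $\sum_nC64^ne^{-c\Lambda(n+1)}\le Ce^{-c\Lambda}$ we have
\[
|S_{T_{n+1}}-S_{T_n}|\le\Lambda(n+1)2^{-n/2}\qquad\text{for all }T\text{ and }n .
\]
Also $S_{T_n}\to S_T$ in $L^2$. If $2^{-n_0-1}<\mu(T)\le2^{-n_0}$, then $T_{n_0}=\emptyset$. Summing over $n\ge n_0$ and using $r>2$ gives $|S_T|\lesssim\Lambda\mu(T)^{1/r}$. Hence
\[
M_0=\sup_{\mu(T)>0}|S_T|\,\mu(T)^{-1/r}\qquad\text{satisfies}\qquad\Prob(M_0>\Lambda)\le Ce^{-c\Lambda}.
\]

{\bf Step 2. The areas.} For $I\subset\R$ let $\nu(I)=\sum_{i\in I}|d_i|^2$, and define $\tilde\nu$ likewise. If $T\subset I\times\tilde I$, the diagonal terms omitted from $S_T$ contribute at most $(\nu(I)\tilde\nu(\tilde I))^{1/2}$. Therefore
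\begin{equation}\label{tri}
\Bigl|\sum_{(i,j)\in T}g_ig_jd_i\tilde d_j\Bigr|\le(M_0+1)\bigl(\nu(I)\tilde\nu(\tilde I)\bigr)^{1/r}.
\end{equation}
The double integral in the definition of $\cM$ equals
\[
\iint\kappa(\sigma)\tilde\kappa(\sigma')\sum_{a<i+\sigma<j+\sigma'-h<b}g_ig_jd_i\tilde d_j\ d\sigma d\sigma' .
\]
The inner sum runs over a set $T\in\mathcal T$ contained in $I\times\tilde I$, where $I=(a,b)-\sigma$ and $\tilde I=(a,b)+h-\sigma'$.

For fixed $\sigma,\sigma',h$ and disjoint intervals $(a,b)$, the Cauchy--Schwarz inequality gives $\sum(\nu(I)\tilde\nu(\tilde I))^{1/2}\le1$. By \eqref{tri}, the inner sum has $r/2$-variation at most $M_0+1$. Minkowski's inequality proves the lemma with $M=16(M_0+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
{\bf Step 1. Expansion of the data.} Let $F_j$ be a component of $Df_j$ with $D\in\sD_{k+10}$. Since $N=k+14$,
\[
\sum_j\sum_{|\gamma|\le4}\|\cD^\gamma F_j\|_{L^2}^2\lesssim\eps^2 .
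\]
Take a smooth unit scale partition of unity in the unbounded variables of $\Sigma$, indexed by $n\in\Z^2$ or $n\in\Z$. Expand each localized piece of $F_j$ in a Fourier series on a box of side $4$ centred at $(j,n)$, and multiply by a cutoff. On the layer the vertical side of the box is the whole circle. We obtain
\[
F_j(s,y)=\sum_{n}\sum_{\ell\in\Z^3}d_{j,n,\ell}\,\psi_{n,\ell}(s-j,y),\qquad
\sum_{j,n,\ell}\langle\ell\rangle^8|d_{j,n,\ell}|^2\lesssim\eps^2 .
\]
Here $\psi_{n,\ell}$ is continuous, bounded by $1$ and supported in $[-2,2]\times Q_n$. The sets $Q_n\subset\Sigma$ have bounded measure and bounded overlap.

Let the index $\lambda$ consist of $D$, the component, $n$ and $\ell$. Discard the indices whose coefficients all vanish, and write
\[
\sigma_\lambda=\|d_{\cdot,\lambda}\|_{\ell^2}=C\eps\langle\ell\rangle^{-4}\theta_\lambda,\qquad\sum_\lambda\theta_\lambda^2\le1,\qquad L_\lambda=1+\log(1/\theta_\lambda).
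\]

{\bf Step 2. Admissibility.} Let $M_{\lambda\lambda'}$ be given by Lemma \ref{chain} for the sequences $d_{\cdot,\lambda}$ and $d_{\cdot,\lambda'}$. We have $L_\lambda L_{\lambda'}\ge1-\log(\theta_\lambda\theta_{\lambda'})$. So if $\Lambda\ge1$ and $c\Lambda\ge2$, then
\[
\Prob\bigl(M_{\lambda\lambda'}>\Lambda L_\lambda L_{\lambda'}\text{ for some }\lambda,\lambda'\bigr)
\le Ce^{-c\Lambda}\sum_{\lambda,\lambda'}\theta_\lambda^2\theta_{\lambda'}^2\le Ce^{-c\Lambda}.
\]
The quantity $\cM$ is subadditive in each argument. Outside this event, $f^\omega$ therefore satisfies \eqref{adm} with
\[
m(y)=C\Lambda^{1/2}\sum_\lambda\sigma_\lambda L_\lambda\mathbf 1_{Q_n}(y).
\]
The first inequality in \eqref{adm} holds for every choice of signs. Since $\theta_\lambda L_\lambda\lesssim\theta_\lambda^{2/3}$, the numbers $\theta_\lambda L_\lambda$ are bounded in $\ell^3$. Hence
\[
\|m\|_{L^3}+\sup m\lesssim\Lambda^{1/2}\eps\sum_{\ell\in\Z^3}\langle\ell\rangle^{-4}\lesssim\Lambda^{1/2}\eps .
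\]
Take $\Lambda$ to be a small constant times $\rho^2/\eps^2$. For every $\rho>0$ we obtain
\begin{equation}\label{prob}
\Prob(f^\omega\text{ is not }\rho\text{-admissible})\le C\exp(-c\rho^2/\eps^2).
\end{equation}
If $\Lambda$ is not large, this is trivial after increasing $C$.

{\bf Step 3. Conclusion.} Since $\|f^\omega\|_{H^N_\delta}\lesssim\eps$, part (i) follows from \eqref{prob} and Theorem \ref{T1}.

For (ii), \eqref{prob} shows that almost surely $f^\omega$ is $\rho$-admissible for some finite $\rho$. Then $f^\omega/B$ is $\rho_0$-admissible for all $B\ge\rho/\rho_0$. If $z$ is the solution given by Theorem \ref{T1} for $f^\omega/B$, then $Bz(Bt,x)$ is the required solution with background field $Be_1$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

We use a long and weak vortex column, in which the distortions add coherently.

\begin{lemma}\label{column}
For all $\eps\in(0,1)$ and $M>0$ there is a divergence free $U^0\in C_c^\infty(\R^3)$ with $\|U^0\|_{H^j}\le C_j\eps$ and with the following property. No weak solution of \eqref{MHD} on $t\ge0$ with $z_+^0=z_-^0=U^0$ satisfies $\sup_{t\geq 0}\|z(t)\|_{H^1}\le M$.
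\end{lemma}

\begin{proof}
{\bf Step 1. An approximate solution.} Let $(\varrho,\varphi)$ be polar coordinates for $y$, and let $y^\perp=(-x_3,x_2)$. Choose
\begin{itemize}
\item $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$,
\item a real $h\in C_c^\infty(1,2)$ that is not identically zero,
\item $\omega\in C_c^\infty(0,\infty)$ with $\omega(\varrho)=\varrho$ on $[1,2]$.
\end{itemize}
Put $\Theta(\tau,\sigma,y)=\chi(\sigma)h(\varrho)\sin\bigl(\varphi-\tau\chi(\sigma)\omega(\varrho)\bigr)$. For $L\ge1$ let $\eta=\eps L^{-1/2}$ and
\[
U=\eta\Bigl(\p_\varphi\Theta,\ \bigl(\chi(\sigma)\omega(\varrho)-L^{-1}\p_\sigma\Theta\bigr)y^\perp\Bigr),\qquad
P=-\eta^2\chi(\sigma)^2\int_\varrho^\infty\varrho'\omega(\varrho')^2d\varrho',
\]
evaluated at $\tau=\eta t$, $\sigma=x_1/L$. Then $\dv U=0$, and $U^0=U|_{t=0}$ satisfies $\|U^0\|_{H^j}\le C_j\eps$.

For fixed $\sigma$, the field $\chi\omega y^\perp$ is a steady planar vortex with pressure $\eta^{-2}P$, and it transports $\p_\varphi\Theta$. Hence every surviving term of
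\[
\mathcal R_\pm=\p_tU\mp\p_1U+U\cdot\nabla U+\nabla P
\]
contains a factor $\eta/L$. These terms are supported in a set of volume $O(L)$. For $0\le t\le T/\eta$ we obtain
\[
\|\mathcal R_\pm\|_{L^2}\le C_T\eta L^{-1/2},\qquad\|\nabla U\|_{L^\infty}\le C_T\eta .
\]

{\bf Step 2. Comparison.} Suppose that $z$ is a weak solution with the stated data and bound. Then $z_\mp\cdot\nabla z_\pm\in L^\infty_tL^{3/2}$, so $\p_tz\in L^\infty_tH^{-1}$. We may therefore test the equation with $w_\pm=z_\pm-U$, and get
\[
\frac12\frac d{dt}\|w_\pm\|_{L^2}^2=-\int(w_\mp\cdot\nabla U+\mathcal R_\pm)\cdot w_\pm\,dx .
\]
Gronwall's inequality gives $\|w_\pm(T/\eta)\|_{L^2}\le C_TL^{-1/2}$.

At time $T/\eta$ let
\[
\phi=\mathbf 1_{|x_1|\le L}U^1=\eta\,\mathbf 1_{|x_1|\le L}\,h(\varrho)\cos(\varphi-T\varrho).
\]
Then $\int U^1\phi=\|\phi\|_{L^2}^2=c_1\eps^2$, with $c_1>0$ depending only on $h$. An integration by parts in $\varrho$ gives $|\int z_+^1\phi|\le C\eps M/T$. Thus
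\[
c_1\eps^2\le C\eps M/T+C_T\eps L^{-1/2}.
\]
This is false if we choose first $T$ and then $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\mathcal S_M$ be the set of data whose solution exists for $t\ge0$ and has $H^1$ norm at most $M$. It suffices to show that each $\mathcal S_M$ is nowhere dense.

Suppose that $\mathcal S_M$ is dense in a ball with centre $z^*$. Choose $\eps$ so small that $(U^0,U^0)$, given by Lemma \ref{column}, has norm less than half the radius. Then there are $z^{0,n}\in\mathcal S_M$ with
\[
\|z^{0,n}-z^*-(U^0,U^0)(\cdot-ne_2)\|_{H^j}\to0 .
\]
Let $z^n$ be the solution with data $z^{0,n}(\cdot+ne_2)$. These data converge weakly to $(U^0,U^0)$.

The $z^n$ are bounded by $M$ in $L^\infty_tH^1$, and the $\p_tz^n$ are bounded in $L^\infty_tH^{-1}$. So a subsequence converges in $C_{\rm loc}([0,\infty);L^2_{\rm loc})$. The limit is a weak solution with data $(U^0,U^0)$ and with $H^1$ norm at most $M$. This contradicts Lemma \ref{column}.
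\end{proof}

\end{document}
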